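\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,enumerate,hyperref}
\usepackage[all]{xy}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\Kc}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Mot}{\mathtt{Mot}^{\mathrm{cb}}}
\newcommand{\Motc}{\mathtt{Mot}_{\CC}}
\newcommand{\Cat}{\mathtt{dgCat}^{\mathrm{cb}}}
\newcommand{\Br}{\mathtt{Br}}
\newcommand{\bU}{\mathbf U}
\newcommand{\oh}{\otimes_h}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\BAR}{\mathrm{Bar}}
\newcommand{\ul}{\underline}

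\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{Rem}{Remark}

\begin{document}

\title{$C^*$-algebras as noncommutative motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kasparov theory and localizing motives are the bivariant $\K$-theories of the
analytic and the algebraic branch of noncommutative geometry. We show that for
nuclear $C^*$-algebras the former is an instance of the latter. We consider dg
categories whose morphism complexes consist of operator spaces, and prove that
their universal localizing invariant embeds the Kasparov category of separable
nuclear $C^*$-algebras fully faithfully. The universal coefficient theorem is
not assumed, and the definition of the invariant mentions neither involutions
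nor continuous homotopies. We deduce that a single stable $\infty$-category
contains both bivariant theories as full subcategories, and that the motive
classifies all stable Kirchberg algebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Noncommutative geometry has two bivariant $\K$-theories. Kasparov's theory
\cite{Kas2} organizes separable $C^*$-algebras into a stable $\infty$-category
$\KK$ \cite{LN,BEL}. Its algebraic counterpart is the stable $\infty$-category
$\Motc$ of localizing motives of dg categories \cite{Tab,CiT,BGT}. The two have
strikingly parallel formal properties, and a dictionary between the subjects
was recently drawn up by Mukherjee and Nikolaus \cite{MN}. There is even a
functor from one to the other, which goes back to Mahanta \cite{Mah1,Mah2}. It
sends a $C^*$-algebra $B$ to the motive $U^\delta(\Kc\otimes B)$ of the abstract
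algebra underlying its stabilization. This functor forgets the norm, and we know
of no general way to recover a Kasparov module from a morphism between such
motives.

In \cite{Draw} Mahanta asked for a common framework: one stable
$\infty$-category, receiving the objects of both subjects, in which algebraic
$\K$-theory and $\KK$-theory both occur as mapping spectra. He also suggested
that it might yield a complete invariant beyond the class of stable Kirchberg
algebras satisfying the universal coefficient theorem (UCT). He linked
dendroidal sets to $C^*$-algebras by a chain of adjunctions, and left the
comparison of the $\K$-theories as a conjectural programme.

We construct such a framework for nuclear $C^*$-algebras. An {\em operator dg
category} is a dg category enriched in (ind-)operator spaces with respect to the
Haagerup tensor product. Unital $C^*$-algebras and ordinary dg categories are
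both examples. Let $U$ be the universal localizing invariant of operator dg
categories, and let $\Mot$ be its target. Our results are as follows.

\begin{enumerate}
\item The functor $U$ induces an exact functor $\KK\to\Mot$. For separable
$C^*$-algebras $A,B$ with $A$ nuclear, the resulting map
\[\KK(A,B)\longrightarrow\Hom_{\Mot}(U(A),U(B))\]
is an equivalence of spectra (Theorem \ref{main}).
\item The inclusion of ordinary dg categories induces $L:\Motc\to\Mot$, and
$\Hom(LM,U(B))\simeq\Hom(M,U^\delta(\Kc\otimes B))$ for all $M\in\Motc$
(Proposition \ref{adjoint}). Gluing along $L$ gives a stable $\infty$-category
$\Br$ that contains both $\Motc$ and the Kasparov category $\KK_{\mathrm{nuc}}$
of separable nuclear $C^*$-algebras as full subcategories (Theorem
\ref{bridge}).
\item Two stable Kirchberg algebras are isomorphic if and only if their motives
in $\Mot$ are, whether or not they satisfy the UCT (Corollary \ref{Kirch}).
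\end{enumerate}

Result (1) is the main one. The table shows that $\Mot$ is defined by the axioms
of the algebraic theory alone. Stability, homotopy invariance, Bott periodicity
and the Kasparov product are all recovered from them.

\begin{table}[h]
\centering\small
\caption{Three universal invariants}
\begin{tabular}{|l|l|l|l|}\hline
& {\bf Analytic} & {\bf Algebraic} & {\bf This article}\\ \hline
{\bf Objects} & $C^*$-algebras & dg categories & operator dg categories\\ \hline
{\bf Morphisms} & $*$-homomorphisms & dg functors & completely bounded\\
&&& dg functors\\ \hline
{\bf Axioms} & homotopy invariance, & localization, & localization,\\
& stability, split exactness & filtered colimits & filtered colimits\\ \hline
{\bf Target} & $\KK$ & $\Motc$ & $\Mot$\\ \hline
\end{tabular}
\end{table}

The bridge between the two subjects is the following commutative diagram, in
which the hooked arrows are fully faithful:
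\[\xymatrix@C=4pc{
\Motc\ \ar@{^{(}->}[r]\ar[dr]_L & \Br\ar[d] &
\ \KK_{\mathrm{nuc}}\ar@{_{(}->}[l]\ar@{^{(}->}[dl]^U\\ & \Mot .}\]

\subsection{Bivariant homology theories}
For $A=\CC$ the comparison of the algebraic and the analytic theory is Karoubi's
conjecture, proved by Suslin and Wodzicki \cite{SW} after work of Higson
\cite{Hig2}. Theorem \ref{bridge} is a bivariant form of it. Bivariant theories
that contain algebras without involution have been built by Cuntz, Meyer and
Rosenberg \cite{CMR}, by Corti\~nas and Thom \cite{CoT}, and recently by Datta
and Mukherjee \cite{DM}. They impose a form of homotopy invariance and of
stability. As far as we know, none of them has been shown to recover Kasparov's
groups for all nuclear $C^*$-algebras.

The difficulty in (1) is that a morphism $U(A)\to U(B)$ may pass through dg
categories that are neither self-adjoint nor concentrated in degree zero. We
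overcome it by extending $\KK(A,-)$ to a localizing invariant of all operator dg
categories. Paschke duality \cite{Pas,Val,Ska1,Tho} expresses $\KK(A,B)$ through
the commutant of $A$ in the corona algebra of $\Kc\otimes B$. This commutant
still makes sense when $B$ is replaced by an operator space. Our key technical
result, Theorem \ref{key}, says that for nuclear $A$ the resulting functor is
exact and turns the Haagerup tensor product into an {\em algebraic} tensor
product. It therefore commutes with Drinfeld quotients.

Several other ideas are borrowed. The final Yoneda argument is modelled on
Higson's \cite{Hig1}. Calkin categories are central to Efimov's computation of
morphisms between localizing motives \cite{Efi}, which guided us. The Haagerup
tensor product underlies the Morita theory of Blecher, Muhly and Paulsen
\cite{BMP} and Mesland's approach to the Kasparov product \cite{Mes}.

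\begin{Rem}
The scope of the results should be kept in mind. The category $\Mot$ is
introduced here, and we do not claim that $\KK_{\mathrm{nuc}}$ embeds in $\Motc$
itself. Result (1) is false for general $A$ (Remark \ref{sharp}). Finally, our
algebraic objects are dg categories. The $\K$-theory of $\infty$-operads, which
also figures in the programme of \cite{Draw}, is not treated.
\end{Rem}

\smallskip\noindent{\bf Notations and conventions:}
The ground field is $\CC$ and differentials lower degree. We write
$H=\ell^2(\NN)$ and $\Kc=\Kc(H)$. The algebra $B^+$ is obtained from $B$ by
adjoining a new unit. In a stable $\infty$-category $\Hom$ is the mapping
spectrum and $[-,-]=\pi_0\Hom$. The letter $\K$ stands for nonconnective
algebraic $\K$-theory. As with matrix indices, $\cC(x,y)$ denotes the morphisms
{\em from $y$ to $x$}. We pass to a larger universe when needed.

\section{Operator dg categories}

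\subsection{Operator spaces}
Our reference is \cite{ER}. Let $\cO$ be the category of complete operator
spaces and completely bounded maps. For $x\in M_{n,r}(X)$ and $y\in M_{r,m}(Y)$
let $x\odot y$ be the matrix with entries $\sum_k x_{ik}\otimes y_{kj}$. The
{\em Haagerup tensor product} $X\oh Y$ is the completion of $X\otimes Y$ for the
matrix norms
\[\|u\|=\inf\{\|x\|\,\|y\| : u=x\odot y\}.\]
It makes $\cO$ a (nonsymmetric) monoidal category, and it preserves complete
quotient maps. If $H_c$ and $H_r$ are the column and the row Hilbert space, then
$H_c\oh X\oh H_r=\Kc\otimes X$, the completion of the finite matrices over $X$.
By a theorem of Blecher \cite{Ble}, the algebras for $\oh$ are, up to
isomorphism, the closed algebras of Hilbert space operators.

To have direct sums and filtered colimits we pass to $\cV=\mathrm{Ind}(\cO)$.
The product $\oh$ extends to $\cV$ by filtered colimits, and then to chain
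complexes. The same goes for additive functors from $\cO$ to $\cO$ or to vector
spaces, and for natural transformations between them. We keep the same symbols
for these extensions. Vector spaces form a full monoidal subcategory of $\cV$,
namely the ind-objects of finite dimensional spaces, and they commute with every
object under $\oh$. The inclusion has a right adjoint $X\mapsto X^\delta$, the
underlying vector space.

\begin{defn}
Put $\Gamma(X)=\ell^\infty(\NN,\Kc\otimes X)$. A complex $C$ in $\cV$ is {\em
acyclic} if the complex of vector spaces $\Gamma(C)$ is acyclic. A {\em
quasi-isomorphism} is a chain map with acyclic cone.
\end{defn}

Thus acyclicity means exactness with bounds that are uniform over all matrix
sizes. If $X'\subseteq X$ is a closed subspace, then $0\to X'\to X\to X/X'\to0$
is acyclic. The functors $X^\delta$ and $\Kc\otimes X$ are natural retracts of
$\Gamma(X)$, so they preserve acyclicity.

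\begin{defn}
An {\em operator dg category} is a small category enriched in chain complexes in
$\cV$. With the enriched functors these form a category $\Cat$. Applying
$(-)^\delta$ to the morphism complexes of $\cC$ gives an ordinary dg category
$\cC^\delta$. A functor is a {\em quasi-equivalence} if it induces
quasi-isomorphisms on morphism complexes and is essentially surjective on
$H_0((-)^\delta)$.
\end{defn}

\begin{ex}
A unital $C^*$-algebra is an operator dg category with one object. Every
ordinary dg category is an operator dg category, and there is a natural functor
$\cC^\delta\to\cC$ in $\Cat$.
\end{ex}

\subsection{Localizing invariants}
Let $\cA\subseteq\cB$ be a full subcategory. Following Drinfeld \cite{Dri}, the
quotient $\cB/\cA$ is obtained by freely adjoining, for each $a\in\cA$, an
endomorphism $\epsilon_a$ of degree one with $d\epsilon_a=\id_a$. Explicitly,
$(\cB/\cA)(x,y)$ is the cone of the composition map $\BAR(x,y)\to\cB(x,y)$,
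where $\BAR(x,y)$ is the total complex of the simplicial object
\begin{equation}\label{bar}
\BAR_n(x,y)=\bigoplus_{a_0,\dots,a_n\in\cA}
\cB(x,a_0)\oh\cB(a_0,a_1)\oh\cdots\oh\cB(a_n,y).
\end{equation}
If $x$ or $y$ lies in $\cA$, then inserting its identity is an extra degeneracy,
and $\BAR_\bullet(x,y)\to\cB(x,y)$ is a simplicial homotopy equivalence. An
object is {\em contractible} if its identity is a boundary.

\begin{defn}\label{loc}
A {\em localizing invariant} is a functor $E$ from $\Cat$ to a stable
$\infty$-category with small colimits, such that
\begin{enumerate}[(a)]
\item $E$ inverts quasi-equivalences, and $E(\cC)=0$ if all objects of $\cC$ are
contractible;
\item $E(\cA)\to E(\cB)\to E(\cB/\cA)$ is a fibre sequence for every full
subcategory $\cA\subseteq\cB$, the null-homotopy being given by
$E(\cA/\cA)=0$;
\item $E$ preserves filtered colimits.
\end{enumerate}
We denote the universal localizing invariant by $U:\Cat\to\Mot$.
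\end{defn}

Universality means that composition with $U$ identifies the $\infty$-category of
colimit preserving functors out of $\Mot$ with that of localizing invariants. We
use the same letter for an invariant and its extension to $\Mot$. Existence is
formal, as in \cite[Proposition 5.3.6.2]{Lur}: in a larger universe, localize
the presheaves of spectra on $\Cat$ at the relations (a)--(c), and take the
stable subcategory generated by the representables under small colimits.

Call $\cA\subseteq\cB$ {\em dense} if all objects of $\cB/\cA$ are contractible.
This holds, for example, if every object of $\cB$ is a retract of one in $\cA$.
In that case $U(\cA)\simeq U(\cB)$. We may therefore add zero objects and split
idempotents without further mention. In particular, nonunital homomorphisms
between unital algebras induce maps of motives.

For ordinary dg categories, conditions (a)--(c) describe the usual finitary
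localizing invariants. We write $U_\CC$ for the universal one and $\Motc$ for
its target. There is a natural equivalence
$\Hom(U_\CC(\CC),U_\CC(\cD))\simeq\K(\cD)$ \cite{Tab,CiT,BGT}. For
$\cC\in\Cat$ we put $U^\delta(\cC)=U_\CC(\cC^\delta)$.

\subsection{The action of ordinary dg categories}
If $\cE\in\Cat$ and $\cD$ is an ordinary dg category, then $\cE\otimes\cD$ is an
operator dg category, because vector spaces are central in $\cV$.

\begin{lem}\label{action}
The functor $\cD\mapsto U(\cE\otimes\cD)$ is a localizing invariant of ordinary
dg categories. Hence there is a map
\[\lambda:\K(\cD)\to\Hom(U(\cE),U(\cE\otimes\cD)),\]
natural in $\cD$, that sends the class of an object $d$ to $U(-\otimes d)$.
\end{lem}

\begin{proof}
Condition (c) is clear. Condition (a) holds because quasi-isomorphisms of
complexes of vector spaces are homotopy equivalences. For (b), let
$\cD'\subseteq\cD$ be a full subcategory. The simplicial object \eqref{bar} of
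$\cE\otimes\cD'\subseteq\cE\otimes\cD$ is the levelwise tensor product of those
of $\cE\subseteq\cE$ and of $\cD'\subseteq\cD$. The first factor is simplicially
homotopy equivalent to the constant object $\cE(x,y)$. So
$(\cE\otimes\cD)/(\cE\otimes\cD')\to\cE\otimes(\cD/\cD')$ is a
quasi-equivalence. The map $\lambda$ is the effect on mapping spectra of the
induced functor $\Motc\to\Mot$.
\end{proof}

Taking for $\cD$ the category with two isomorphic copies of $\CC$, we see that
isomorphic functors induce homotopic maps of motives. Taking $\cE=\CC$ we obtain
a colimit preserving functor $L:\Motc\to\Mot$. The functor $\cC^\delta\to\cC$
gives a natural map $c:LU^\delta(\cC)\to U(\cC)$.

\section{Motives associated with $C^*$-algebras: Calkin categories}

For an operator space $X$ let $M(X)$ be the space of $\NN\times\NN$ matrices $z$
over $X$ whose finite truncations are bounded in norm, and such that $kz$ and
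$zk$ lie in $\Kc\otimes X$ for all $k\in\Kc$. If $B$ is a unital $C^*$-algebra,
then $M(B)$ is the multiplier algebra of $\Kc\otimes B$. In general an embedding
$X\subseteq B$ makes $M(X)$ a closed subspace of $M(B)$. It is a bimodule over
the algebra $M(\CC)$ of bounded operators on $H$, and it is functorial in
$X\in\cO$.

We call the elements of $\Kc\otimes X$ {\em compact}, and we write $\equiv$ for
congruence modulo compact matrices. Put $Q(X)=M(X)/(\Kc\otimes X)$. The same
terms apply to rectangular matrices between other separable Hilbert spaces. For
instance, if $z\in M(X)$, then $1\otimes z$ is a matrix of the same kind on
$H\otimes H$.

The rows and columns of these matrices converge in norm. Hence $\odot$ extends
to an associative, completely contractive product
$M(X)\oh M(Y)\to M(X\oh Y)$. It is balanced over $M(\CC)$, and $x\odot y$ is
compact if $x$ or $y$ is. So it descends to $Q(X)\oh Q(Y)\to Q(X\oh Y)$.

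\begin{defn}
Let $\cC\in\Cat$. The {\em Calkin category} $Q\cC$ has the objects of $\cC$ and
the morphism complexes $Q(\cC(x,y))$. The category $M\cC$ has two objects
$x_1,x_\infty$ for every $x\in\cC$. Its morphism complexes, for the four pairs
of sizes, are
\[\begin{pmatrix}\cC(x,y)&\cC(x,y)\oh H_r\\ H_c\oh\cC(x,y)&M(\cC(x,y))
\end{pmatrix}.\]
The objects $x_1$ span a copy of $\cC$. There is a functor $M\cC\to Q\cC$
sending $x_\infty$ to $x$ and $x_1$ to a zero object.
\end{defn}

\begin{prop}\label{calkin}
We have $U(M\cC)=0$ and $U^\delta(M\cC)=0$. The functor $M\cC/\cC\to Q\cC$ is a
quasi-equivalence. Hence there is a natural equivalence
$\partial:\Omega U(Q\cC)\to U(\cC)$.
\end{prop}

\begin{proof}
The objects $x_\infty$ span a dense subcategory $\cE\subseteq M\cC$. Let $\cD$
be the ordinary linear category with the objects $\CC$ and $H$ and all bounded
operators. Fix a unitary $H\otimes H\cong H$. Then $z\otimes b\mapsto b\otimes
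z$ is a functor $\cE\otimes\cD\to\cE$, and its composite with $-\otimes\CC$ is
the identity. Since $\CC\oplus H\cong H$, the class of $\CC$ in $\K_0(\cD)$
vanishes. By Lemma \ref{action} the identity of $U(\cE)$ is zero. The same
argument applies to $U^\delta$.

For $\cC\subseteq M\cC$, the complex $\BAR(x_\infty,y_\infty)$ is obtained by
applying $H_c\oh-\oh H_r$ to the bar complex of $\cC\subseteq\cC$. It is thus
homotopy equivalent to $\Kc\otimes\cC(x,y)$. The cone of
$\Kc\otimes\cC(x,y)\to M(\cC(x,y))$ maps quasi-isomorphically to $Q(\cC(x,y))$.
The other morphism complexes of $M\cC/\cC$ are contractible.
\end{proof}

\subsection{Functoriality}
For a $C^*$-algebra $B$ put $U(B)=\fib(U(B^+)\to U(\CC))$, and define
$U^\delta(B)$ likewise. For unital $B$ this agrees with the previous meaning,
since $B^+=B\times\CC$. The proof of the next lemma is a two-object version of
Tamme's proof of excision \cite{Tam}.

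\begin{lem}\label{excision}
If $I$ is a closed ideal in a separable $C^*$-algebra $B$, then
$U(I)\to U(B)\to U(B/I)$ is a fibre sequence.
\end{lem}

\begin{proof}
We may assume that $B$ is unital. Let $\cL$ be the category with two objects
$p,q$ and
\[\begin{pmatrix}\cL(p,p)&\cL(p,q)\\ \cL(q,p)&\cL(q,q)\end{pmatrix}
=\begin{pmatrix}I^+&I\\ B&B\end{pmatrix}.\]
For the subcategory $\{q\}$, the unit of $B$ provides an extra degeneracy, which
shows that $\BAR(p,p)$ is homotopy equivalent to $I$. Thus $\cL/\{q\}$ is
quasi-equivalent to $\CC$, up to a zero object.

For the subcategory $\{p\}$ we have $\BAR_n(q,q)=B\oh(I^+)^{\oh n}\oh I$, with
an augmentation to $I$. Let $(u_k)$ be an increasing approximate unit of $I$
with $u_0=0$, and put $h_k=(u_k-u_{k-1})^{1/2}$. The series
$\sum_k xh_k\otimes h_k$ converges in $I\oh I$ for $x\in I$, because the column
$(h_k)$ has norm at most one and the row $(xh_k)$ converges. It defines a
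completely contractive, left $B$-linear right inverse of the multiplication
$I\oh I\to I$. Applied to the last factor, this is an extra degeneracy. Hence
$\cL/\{p\}$ is quasi-equivalent to $B/I$, up to a zero object.

We obtain fibre sequences
\[U(B)\to U(\cL)\to U(\CC),\qquad U(I^+)\to U(\cL)\to U(B/I).\]
They identify both $\fib(U(B)\to U(B/I))$ and $U(I)$ with the fibre of
$U(\cL)\to U(\CC)\oplus U(B/I)$. The identification is natural for unital
homomorphisms $B\to B'$ that restrict to the identity of $I$. Applying this to
$I^+\to B$ shows that the canonical map $U(I)\to\fib(U(B)\to U(B/I))$ is an
equivalence.
\end{proof}

We recall two theorems of Higson. A split exact, $\Kc$-stable functor from
separable $C^*$-algebras to abelian groups is homotopy invariant
\cite[Theorem 3.2.2]{Hig2}. A split exact, $\Kc$-stable, homotopy invariant
functor to an additive category factors through Kasparov's category \cite{Hig1}.
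Moreover, $\KK$ is the $\infty$-categorical localization of separable
$C^*$-algebras at the $\KK$-equivalences, and its fibre sequences come from
semisplit extensions \cite{LN,BEL}.

\begin{prop}\label{functor}
The assignment $B\mapsto U(B)$ induces an exact functor $\KK\to\Mot$.
\end{prop}

\begin{proof}
Let $B$ be unital. Define $\cB\subseteq MB$ by shrinking the endomorphism
algebra of the infinite object to $(\Kc\otimes B)^+$. That object is dense in
$\cB$, and the computation in Proposition \ref{calkin} shows that $\cB/B$ is
quasi-equivalent to $\CC$, up to a zero object. So the corner embedding induces
$U(B)\simeq U(\Kc\otimes B)$. By Lemma \ref{excision} this extends to all
separable $B$. Higson's first theorem, applied to $[N,U(-)]$ for every
$N\in\Mot$, shows that $U$ is homotopy invariant. By his second theorem $U$
inverts $\KK$-equivalences. Exactness follows from Lemma \ref{excision}.
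\end{proof}

\section{Paschke duals and the Bridge}

Fix a nonzero separable unital nuclear $C^*$-algebra $A$, and a faithful unital
representation $\pi$ of $A$ on $H$ with infinite multiplicity. Each $a\in A$
gives two elements of $M(A)$: the scalar matrix $\pi(a)$, and the diagonal
matrix $\ul a$ with constant entry $a$. Nuclearity enters through the following
two known theorems.

\begin{thm}[Kasparov \cite{Kas1}]\label{absorb}
There is an isometry $V\in M(A)$ with $\pi(a)V\equiv V\ul a$ for all $a\in A$.
\end{thm}

For an operator space $X$ put
\[D_A(X)=\{z\in M(X):\pi(a)z\equiv z\pi(a)\text{ for all }a\in A\},\qquad
P_A(X)=D_A(X)/(\Kc\otimes X).\]
For a unital $C^*$-algebra $B$, this is the commutant $P_A(B)$ of $\pi(A)$ in
the corona algebra $Q(B)$. More generally, let $\rho:A\to M(B)$ be a unital
$*$-homomorphism. A unitary in the commutant of $\rho(A)$ in $Q(B)$ lifts to an
operator between two copies of $(H\otimes B,\rho)$, and this is a Kasparov
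module. We obtain a homomorphism $\kappa$ from the topological $\K_1$-group of
the commutant to $\KK_0(A,B)$.

\begin{thm}[Paschke duality]\label{paschke}
For every separable unital $C^*$-algebra $B$, the map
$\kappa:\K_1^{\mathrm{top}}(P_A(B))\to\KK_0(A,B)$ is an isomorphism.
\end{thm}

This is \cite[Theorem 3.2]{Tho} for the representation $\pi\oplus0$, which is
absorbing by \cite{Kas1}; see also \cite{Val,Ska1}.

We regard $P_A$ as a functor to vector spaces. It is lax monoidal under $\odot$,
so every $P_A(X)$ is a bimodule over the ring $\Lambda=P_A(\CC)$.

\begin{defn}
The {\em Paschke dual} $P_A\cC$ of an operator dg category $\cC$ is the ordinary
dg category with the objects of $\cC$ and the morphism complexes
$P_A(\cC(x,y))$. We put $F_A(\cC)=\Omega\K(P_A\cC)$.
\end{defn}

The following theorem is proved in the appendix (Section \ref{app}).

\begin{thm}\label{key}
Let $X$ and $Y$ be operator spaces.
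\begin{enumerate}
\item $P_A(X)$ is flat as a left and as a right $\Lambda$-module.
\item The product $P_A(X)\otimes_\Lambda P_A(Y)\to P_A(X\oh Y)$ is bijective.
Here $\otimes_\Lambda$ is the algebraic tensor product.
\item $P_A$ sends acyclic complexes in $\cV$ to acyclic complexes.
\end{enumerate}
\end{thm}

\begin{prop}\label{Floc}
The functor $\cC\mapsto U_\CC(P_A\cC)$ is a localizing invariant of operator dg
categories. In particular, so is $F_A$.
\end{prop}

\begin{proof}
Write $P=P_A$. It preserves filtered colimits by construction. Constant diagonal
matrices give a functor $\cC^\delta\to P\cC$ that is the identity on objects.
Together with Theorem \ref{key}(3) this shows that $P$ preserves
quasi-equivalences and contractible objects. It remains to prove that
$P\cB/P\cA\to P(\cB/\cA)$ is a quasi-equivalence.

Parts (1) and (2) of Theorem \ref{key} extend to $\cV$ by filtered colimits. We
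claim that for every complex $C$ in $\cV$, the complex $P(C)$ is homotopically
flat over $\Lambda$, that is, tensoring with it preserves acyclicity. Indeed,
$\cV$ has kernels, so $C$ is the filtered colimit of its truncations
$\tau_{\geq m}C$. Each $P(\tau_{\geq m}C)$ is a bounded below complex of flat
modules.

For $R=\CC$ or $R=\Lambda$, let $\BAR^R(x,y)$ be the total complex with terms
\[\bigoplus_{a_0,\dots,a_n\in\cA}
P\cB(x,a_0)\otimes_R\cdots\otimes_R P\cB(a_n,y).\]
The morphism complex of $P\cB/P\cA$ is the cone of $\BAR^\CC(x,y)\to P\cB(x,y)$.
By Theorem \ref{key}(2), that of $P(\cB/\cA)$ is the cone of
$\BAR^\Lambda(x,y)\to P\cB(x,y)$.

Restricted to $P\cA$, both $\BAR^R(x,-)$ are resolutions of the right
$P\cA$-module $P\cB(x,-)$, by the extra degeneracy. They are filtered by $n$,
and the layers are sums of modules $N\otimes_RP\cA(a,-)$ with $N$ homotopically
flat over $R$. So both are homotopically flat over $P\cA$. The quasi-isomorphism
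between them therefore survives tensoring over $P\cA$ with $P\cB(-,y)$. This
says that $\BAR^\CC(x,y)\to\BAR^\Lambda(x,y)$ is a quasi-isomorphism.
\end{proof}

We now compare $F_A$ with the functor corepresented by $U(A)$. Since the
morphisms of $P_A\cC$ commute with $\pi(A)$, the formula
$a\otimes z\mapsto\pi(a)z$ defines a functor $\mu:A\otimes P_A\cC\to Q\cC$ in
$\Cat$, natural in $\cC$. Let $\gamma$ be the composite
\[\Omega\K(P_A\cC)\xrightarrow{\ \lambda\ }
\Hom(U(A),\Omega U(A\otimes P_A\cC))\xrightarrow{\ \partial\circ\mu\ }
\Hom(U(A),U(\cC)).\]
Its adjoint $U(A)\otimes F_A(\cC)\to U(\cC)$ is a natural transformation between
localizing invariants, by Proposition \ref{Floc}. So $\gamma$ extends to a
natural transformation
\[\gamma:F_A(N)\to\Hom(U(A),N),\qquad N\in\Mot.\]

\begin{lem}\label{unit}
There is a class $1_A\in\pi_0F_A(A)=\K_1(P_A(A))$ with $\gamma(1_A)=\id_{U(A)}$
and $\kappa(1_A)=\pm\id_A$.
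\end{lem}

\begin{proof}
Let $\cT\subseteq(M\CC)^\delta$ be the linear subcategory generated by the
finitely supported rows and columns, the unilateral shift and its adjoint. It
contains $\CC$ as the object of size one, and $\cT/\CC$ is quasi-equivalent to
$\CC[t^{\pm1}]$, up to a zero object. The boundary map
$\K_1(\CC[t^{\pm1}])\to\K_0(\CC)$ sends $[t]$ to $\pm1$, the index of the shift.
Let $\tau=\pm[t]$ be the class with boundary $1$.

Let $s,v\in Q(A)$ be the images of the shift and of the isometry $V$ of Theorem
\ref{absorb}. Then $\pi(a)v=v\ul a$ and $v^*\pi(a)=\ul av^*$. So
$t^k\mapsto vs^kv^*$ is a nonunital homomorphism $j:\CC[t^{\pm1}]\to P_A(A)$.
We put $1_A=j_*\tau$.

The homomorphism $\mu\circ(A\otimes j)$ sends $a\otimes t^k$ to
$v(s^k\ul a)v^*$. As a functor it is isomorphic, via $v$, to
$\iota:a\otimes t^k\mapsto s^k\ul a$. The evident functor $A\otimes\cT\to MA$ is
the identity on the subcategory $A$ and induces $\iota$ on the quotients. Since
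$\lambda$ is natural, it commutes with boundary maps. Therefore
\[\gamma(1_A)=\partial\,\iota_*\lambda(\tau)=\lambda(1)=\id_{U(A)}.\]

Next let $P'$ be the commutant of $\{\ul a\oplus\pi(a):a\in A\}$ in $M_2(Q(A))$.
The matrix with $v$ in the lower left corner and zeros elsewhere is a partial
isometry in $P'$. It shows that the unitaries $s\oplus1$ and
$1\oplus(vsv^*+1-vv^*)$ have the same class in $\K_1^{\mathrm{top}}(P')$. Up to
degenerate modules, the second gives $\pm\kappa(1_A)$. The first gives the shift
on $H\otimes A$ with the action $a\mapsto\ul a$. This operator commutes with the
action, is isometric, and has cokernel $A$. Its class is therefore $\pm\id_A$.
\end{proof}

\begin{thm}\label{main}
Let $A$ and $B$ be separable $C^*$-algebras, with $A$ nuclear. Then
\[U:\KK(A,B)\longrightarrow\Hom_{\Mot}(U(A),U(B))\]
is an equivalence of spectra, and $U(A)$ is a compact object of $\Mot$. In
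particular, $U:\KK_{\mathrm{nuc}}\to\Mot$ is fully faithful.
\end{thm}

\begin{proof}
The functor $U$ is exact, and we may suspend either $A$ or $B$. So it suffices
to treat $\pi_0$. As $A$ is a summand of $A^+$ in $\KK$, we may assume that $A$
is unital and nonzero. For $N\in\Mot$ define
\[\beta:[U(A),N]\to\pi_0F_A(N),\qquad\beta(f)=F_A(f)(1_A).\]
By naturality of $\gamma$ and Lemma \ref{unit},
$\gamma\beta(f)=f\circ\gamma(1_A)=f$. Thus $\beta$ is injective, and $[U(A),-]$
is a natural retract of $\pi_0F_A$. The latter preserves direct sums, so $U(A)$
is compact.

Put $h(B)=\pi_0F_A(U(B))$. By Proposition \ref{functor} this is a functor on
$\KK$. For unital $B$ it is the algebraic $\K$-group $\K_1(P_A(B))$, which
surjects onto $\K_1^{\mathrm{top}}(P_A(B))$. We claim that this surjection is
injective. There is a canonical homomorphism
\[C([0,1],P_A(B))\to P_A(C([0,1],B)),\]
compatible with evaluations. Through it, a path of invertible matrices over
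$P_A(B)$ defines an element of $h(C([0,1],B))$. As $h$ is homotopy invariant,
the two endpoints have the same class in $h(B)$. This proves the claim.

Theorem \ref{paschke} now gives an isomorphism $\kappa:h(B)\to\KK_0(A,B)$,
natural for unital $*$-homomorphisms. By passing to $B^+$ and splitting off
$\CC$, we extend it to all separable $B$, naturally for all $*$-homomorphisms.
It is then natural for all morphisms in $\KK$, since $\KK$ is a localization.
For $x\in\KK_0(A,B)$ we get
\[\kappa\beta(U(x))=\kappa(h(x)(1_A))=x\circ\kappa(1_A)=\pm x.\]
So $\beta\circ U$ is bijective. Since $\beta$ is injective, $U$ is bijective.
\end{proof}

\subsection{The rest of the bridge}
It remains to relate $\Mot$ to $\Motc$. Closed ideals of $C^*$-algebras are
Tor-unital \cite{SW}. Hence $U^\delta$ sends all extensions of $C^*$-algebras to
fibre sequences, by \cite{Tam} or by the proof of Lemma \ref{excision} with
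algebraic tensor products.

If $D$ is a stable $C^*$-algebra, the corner embedding $D\to\Kc\otimes D$
induces an equivalence on $U^\delta$. Indeed, up to an isomorphism it is
conjugation by an isometry in the multiplier algebra of $D$. Such a conjugation
is isomorphic to the identity functor, compatibly on the multiplier algebra and
on its quotient by $D$. By excision it induces the identity of $U^\delta(D)$.

\begin{prop}\label{adjoint}
Let $D$ be a separable stable $C^*$-algebra and let $M\in\Motc$. Then
\[\varphi:\Hom(M,U^\delta(D))\to\Hom(LM,U(D)),\qquad g\mapsto c\circ Lg,\]
is an equivalence.
\end{prop}

\begin{proof}
Since $M$ is arbitrary it suffices to treat $\pi_0$. Put
$G(\cC)=\Omega U^\delta(Q\cC)$. Proposition \ref{Floc} for $A=\CC$ shows that
$G$ is a localizing invariant, so it extends to $G:\Mot\to\Motc$. Because
$U^\delta(M\cC)=0$, the sequence $\cC\to M\cC\to Q\cC$ gives a natural map
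$\sigma:U^\delta(\cC)\to G(\cC)$. Let $\varepsilon$ be the composite
\[LG(\cC)\xrightarrow{\ \Omega c\ }\Omega U(Q\cC)\xrightarrow{\ \partial\ }
U(\cC).\]
Naturality of $c$ gives $\varepsilon\circ L\sigma\simeq c$.

By the universal properties, $\varepsilon$ extends to $\varepsilon:LG\to\id$ on
$\Mot$, and the restriction of $\sigma$ to ordinary dg categories extends to
$\eta:\id\to GL$ on $\Motc$. On ordinary dg categories $c$ is the identity.
Hence $\varepsilon L\circ L\eta\simeq\id_L$. It follows that
\[\psi:[LM,U(D)]\to[M,G(D)],\qquad f\mapsto G(f)\circ\eta_M,\]
is injective, with left inverse $g\mapsto\varepsilon\circ Lg$. Naturality of
$\sigma$ along $\cC^\delta\to\cC$, for $\cC=D^+$ and $\cC=\CC$, gives
$\psi\varphi(g)=\sigma_D\circ g$.

For a unital $C^*$-algebra $B$, excision for $\Kc\otimes B\to M(B)\to Q(B)$
identifies $G(B)$ with $U^\delta(\Kc\otimes B)$, and $\sigma_B$ with the map
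induced by the corner embedding. This is natural in $B$, so it holds for $D$ as
well. As $D$ is stable, $\sigma_D$ is an equivalence. Thus $\psi\varphi$ is
bijective and $\psi$ is injective, whence $\varphi$ is bijective.
\end{proof}

\begin{defn}
Let $\Br$ be the stable $\infty$-category of triples $(M,N,LM\to N)$ with
$M\in\Motc$ and $N\in\Mot$. For an operator dg category or a $C^*$-algebra $\cC$
put $\bU(\cC)=(U^\delta(\cC),U(\cC),c)$.
\end{defn}

\begin{thm}\label{bridge}
\begin{enumerate}[(i)]
\item On ordinary dg categories, $\bU$ induces a fully faithful exact functor
$\Motc\to\Br$. For every $\cC\in\Cat$ we have
\[\Hom(\bU(\CC),\bU(\cC))\simeq\K(\cC^\delta).\]
\item For separable $C^*$-algebras $A,B$ with $A$ nuclear we have
\[\Hom(\bU(A),\bU(\Kc\otimes B))\simeq\KK(A,B).\]
The assignment $B\mapsto\bU(\Kc\otimes B)$ induces a fully faithful exact
functor $\KK_{\mathrm{nuc}}\to\Br$.
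\end{enumerate}
\end{thm}

\begin{proof}
The mapping spectrum from $(M,N)$ to $(M',N')$ is the fibre product
\[\Hom(M,M')\times_{\Hom(LM,N')}\Hom(N,N').\]
If $LM\to N$ is an equivalence, this is $\Hom(M,M')$. Hence
$M\mapsto(M,LM,\id)$ is fully faithful, and (i) follows. If the target is
$\bU(\Kc\otimes B)$, then by Proposition \ref{adjoint} the fibre product is
$\Hom(N,U(\Kc\otimes B))$. The functor $B\mapsto\bU(\Kc\otimes B)$ is stable and
sends extensions to fibre sequences, so it induces an exact functor on $\KK$ as
in Proposition \ref{functor}. Now (ii) follows from Theorem \ref{main}, applied
to $A$ and to $\Kc\otimes A$.
\end{proof}

For $A=\CC$ the two formulas together say that the algebraic $\K$-theory of
$\Kc\otimes B$ is the topological $\K$-theory of $B$, which is Karoubi's
conjecture.

\section{Prospects: Kirchberg algebras and the UCT}

A {\em Kirchberg algebra} is a separable, nuclear, simple, purely infinite
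$C^*$-algebra. The Kirchberg--Phillips theorem \cite{Phi} says that every
$\KK$-equivalence between stable Kirchberg algebras is the class of a
$*$-isomorphism. Together with Theorem \ref{main} it gives an invariant of the
kind hoped for in \cite{Draw}.

\begin{cor}\label{Kirch}
Let $A$ and $B$ be stable Kirchberg algebras. Every equivalence
$U(A)\simeq U(B)$ in $\Mot$ is induced by a $*$-isomorphism $A\cong B$.
\end{cor}

The next corollary says that the UCT may be verified by constructions that leave
the world of $C^*$-algebras.

\begin{cor}
Let $\mathtt{N}\subseteq\Mot$ be the smallest stable subcategory that is closed
under small colimits and contains the motives of all separable commutative
$C^*$-algebras. A separable nuclear $C^*$-algebra $A$ satisfies the UCT if and
only if $U(A)\in\mathtt{N}$.
\end{cor}

\begin{proof}
The UCT holds for $A$ precisely when $A$ is $\KK$-equivalent to a separable
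commutative $C^*$-algebra \cite[Theorem 23.10.5]{Bla}. This gives one direction.
For the other, note that $U(A)$ and the generators of $\mathtt{N}$ are compact
by Theorem \ref{main}. So if $U(A)\in\mathtt{N}$, then $U(A)$ lies in the thick
subcategory spanned by these generators. By full faithfulness, $A$ lies in the
thick subcategory of $\KK$ spanned by the commutative algebras. The UCT passes
to shifts, cones and retracts.
\end{proof}

\begin{rem}\label{sharp}
Theorem \ref{main} fails for general $A$. Skandalis \cite{Ska2} found an
extension $0\to I\to B\to B/I\to0$ of separable $C^*$-algebras on which $\KK$ is
not half exact. The inclusion of $I$ into the mapping cone of $B\to B/I$ is then
not a $\KK$-equivalence. By Lemma \ref{excision} and homotopy invariance it is a
motivic equivalence. Its cone $Z$ thus satisfies $U(Z)=0$, although
$\KK_0(Z,Z)\neq0$.
\end{rem}

\begin{rem}
Lemma \ref{excision} shows that $U$ factors through $E$-theory. We do not know
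whether $E$-theory computes $[U(A),U(B)]$ for nonnuclear $A$. Nor do we know
whether Theorem \ref{main} remains true for dg categories enriched in Banach
spaces, since the proof of Theorem \ref{key} depends on matrix norms.
\end{rem}

\section{Appendix: Multiplier matrices and the Haagerup tensor product}
\label{app}

We prove Theorem \ref{key}. We first establish its assertions without the
commutation condition, and then restore that condition by averaging.

\begin{lem}\label{partition}
Let countably many matrices $z_i\in M(X_i)$ be given and, for each $n\geq2$, a
finite set $S_n$ of compact matrices. There are finitely supported diagonal
scalar matrices $f_n\geq0$, whose support projections $g_n$ tend to $0$
strongly, such that
\begin{enumerate}[(a)]
\item $\sum_n f_n^2=1$ strongly, and $\sum_n\|[f_n,z_i]\|<\infty$ for every $i$;
\item $\|kf_n\|\leq2^{-n}$ and $\|f_nk\|\leq2^{-n}$ for $k\in S_n$, whenever the
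product is defined.
\end{enumerate}
\end{lem}

\begin{proof}
Embed all the operator spaces in one unital $C^*$-algebra $C$. The finite
coordinate projections form an approximate unit of $\Kc\otimes C$, and the $z_i$
are multipliers. By Arveson's convexity argument \cite{Arv} there are convex
combinations $u_n$ of these projections with $u_{n+1}u_n=u_n$ and $u_n\to1$,
which commute with $z_1,\dots,z_{n+1}$ and fix $S_{n+1}$ up to any prescribed
error. Put $u_0=0$ and $f_n=(u_n-u_{n-1})^{1/2}$. Approximating the square root
by polynomials gives (a), and $f_n^2\leq1-u_{n-1}$ gives (b).
\end{proof}

The column $F=(f_n)_n$ is an isometry. So for a bounded sequence $y_n\in M(X)$,
the matrix $\sum_nf_ny_nf_n=F^*\diag(y_n)F$ belongs to $M(X)$. It is compact if
$\|f_ny_nf_n\|$ is summable or if $\|y_n\|\to0$. Condition (a) implies
\begin{equation}\label{block}
z_i\equiv\sum_nf_nz_if_n=\sum_nf_n(g_nz_ig_n)f_n.
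\end{equation}

\begin{lem}\label{plain}
\begin{enumerate}
\item For $z\in M(X\oh Y)$ there are $x\in M(X)$ and $y\in M(Y)$ with
$z\equiv x\odot y$.
\item If $x\in M(X)$ and $y\in M(Y)$ satisfy $x\odot y\equiv0$, then there is
$e\in M(\CC)$ with $xe\equiv0$ and $(1-e)y\equiv0$.
\item If $C$ is an acyclic complex in $\cV$, then $M(C)^\delta$ is acyclic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose the $f_n$ for $z$. By the definition of the Haagerup norm, the finite
matrix $g_nzg_n$ is within $2^{-n}$ of a product $x_n\odot y_n$ of finite
matrices with $\|x_n\|,\|y_n\|\leq(\|z\|+2)^{1/2}$. Put $x=F^*\diag(x_n)$ and
$y=\diag(y_n)F$, and identify the intermediate Hilbert space with $H$. Then
$x\odot y\equiv z$ by \eqref{block}.

(2) Suppose first that $x$ and $y$ are finite matrices with
$\|x\odot y\|<\epsilon^2$. Write $x\odot y=x'\odot y'$ with
$\|x'\|,\|y'\|<\epsilon$. Then
\[\begin{pmatrix}x&x'\end{pmatrix}\odot\begin{pmatrix}y\\-y'\end{pmatrix}=0\]
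in the algebraic tensor product. Apply all linear functionals on $Y$ to the
columns of the second factor, and let
$\left(\begin{smallmatrix}e&b\\ b^*&d\end{smallmatrix}\right)$ be the orthogonal
projection onto the span of the resulting scalar vectors. This projection
annihilates the first factor and fixes the second. Hence $xe=-x'b^*$ and
$(1-e)y=-by'$. So $0\leq e\leq1$, $\|xe\|<\epsilon$ and $\|(1-e)y\|<\epsilon$.

In general, choose the $f_n$ for $x$ and $y$. Since $x\odot y$ is compact,
$\|g_nx\odot yg_n\|\to0$. Choose finite coordinate projections $p_n$ with
$\|g_nx(1-p_n)\|\to0$ and $\|(1-p_n)yg_n\|\to0$. The finite case, applied to
$g_nxp_n$ and $p_nyg_n$, gives scalar matrices $0\leq e_n\leq p_n$ with
$\|g_nxe_n\|\to0$ and $\|(1-e_n)yg_n\|\to0$. Put $e=\sum_nf_ne_nf_n$. By Lemma
\ref{partition}(a),
\[xe\equiv\sum_nf_n(g_nxe_n)f_n\equiv0,\qquad
(1-e)y\equiv\sum_nf_n((1-e_n)yg_n)f_n\equiv0.\]

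(3) Let $z$ be a cycle of $M(C)^\delta$. Represent it over an operator space and
choose the $f_n$ for that representative. The formulas $r(w)=(g_nwg_n)_n$ and
$r'((y_n))=\sum_nf_ny_nf_n$ define natural transformations $r:M^\delta\to\Gamma$
and $r':\Gamma\to M^\delta$, hence chain maps. As $\Gamma(C)$ is acyclic,
$r'r(z)$ is a boundary. By \eqref{block}, $z-r'r(z)$ is a cycle of the acyclic
subcomplex $(\Kc\otimes C)^\delta$. So $z$ is a boundary.
\end{proof}

The next lemma is a variant of the connections used in the construction of the
Kasparov product \cite{Kas2,Ska1}.

\begin{lem}\label{connection}
Let finitely many matrices $z\in D_A(X_z)$ be given. There is an isometry
$W:H\to H\otimes H$ such that, for all $a\in A$ and all the given $z$,
\[(\pi(a)\otimes1)W\equiv W\pi(a),\qquad(1\otimes z)W\equiv Wz,\qquad
W^*(1\otimes z)\equiv zW^*.\]
\end{lem}

\begin{proof}
Let $v_n$ be the $n$-th column of the isometry $V$ of Theorem \ref{absorb}. It
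is a norm convergent column over $A$ with $v_n^*v_n=1$, and
$\|\pi(a)v_n-v_na\|\to0$. Applying $\pi$ to its entries gives an isometry
$w_n:H\to H\otimes H$. After passing to a subsequence we have
\[\sum_n\|(\pi(a)\otimes1)w_n-w_n\pi(a)\|<\infty\]
for $a$ in a countable dense set $A_0\subseteq A$.

The column $k_n(z)=(1\otimes z)w_n-w_nz$ converges in norm, and its entries are
commutators of $z$ with elements of $\pi(A)$. So it is compact. The same holds
for the row $k_n'(z)=w_n^*(1\otimes z)-zw_n^*$. Apply Lemma \ref{partition} to
the given $z$ and to $\pi(A_0)$, with $S_n$ the set of all $k_n(z)$ and
$k_n'(z)$.

The column $W=(w_nf_n)_n$ is an isometry $H\to\ell^2\otimes H\otimes H$. The
$n$-th components of the three differences in the statement are
\begin{gather*}
\big((\pi(a)\otimes1)w_n-w_n\pi(a)\big)f_n+w_n[\pi(a),f_n],\\
k_n(z)f_n+w_n[z,f_n],\qquad f_nk_n'(z)+[f_n,z]w_n^*.
\end{gather*}
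They are compact and have summable norms, the first for $a\in A_0$. This proves
the three congruences, by density in the first case. Finally, $\pi$ has infinite
multiplicity, so we may identify $(\ell^2\otimes H,1\otimes\pi)$ with $(H,\pi)$.
\end{proof}

For such a $W$ put $\Phi(y)=W^*(1\otimes y)W$. Since $1\otimes y$ commutes with
$\pi(A)\otimes1$, this is a natural transformation $M(X)\to D_A(X)$. For the
given matrices $z$ we have $\Phi(z)\equiv z$. Note that compact matrices belong
to $D_A(X)$, so they may be included among the given ones.

\begin{proof}[Proof of Theorem \ref{key}]
We begin with a claim.
\begin{quote}
$(*)$\quad If $x\in P_A(X)$ and $y\in P_A(Y)$ satisfy $x\odot y=0$, then there
is $e\in\Lambda$ with $xe=0$ and $ey=y$.
\end{quote}
Lift $x$ and $y$ to $D_A(X)$ and $D_A(Y)$. Lemma \ref{plain}(2) gives
$e_0\in M(\CC)$ such that $xe_0$ and $(1-e_0)y$ are compact. Choose $W$ for
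$x$, $y$, $xe_0$ and $(1-e_0)y$, and put $e=\Phi(e_0)\in D_A(\CC)$. Then
\[xe\equiv\Phi(xe_0)\equiv0,\qquad(1-e)y\equiv\Phi((1-e_0)y)\equiv0,\]
which proves $(*)$.

As $\pi$ has infinite multiplicity, $\Lambda$ contains elements $s_1,s_2,\dots$
with $s_i^*s_j=\delta_{ij}$.

(1) Let $\sum_ix_il_i=0$ be a finite relation with $x_i\in P_A(X)$ and
$l_i\in\Lambda$. Put $x=\sum_ix_is_i^*$ and $l=\sum_is_il_i$, so that $xl=0$.
Choose $e$ by $(*)$ with $Y=\CC$, and put $m_i=(1-e)s_i$. Then $x_i=xm_i$ and
$\sum_im_il_i=(1-e)l=0$. By the equational criterion, $P_A(X)$ is a flat right
module. The argument on the left is symmetric.

(2) Every element of $P_A(X)\otimes_\Lambda P_A(Y)$ is an elementary tensor,
since
\[\sum_ix_i\otimes y_i=\Big(\sum_ix_is_i^*\Big)\otimes\Big(\sum_is_iy_i\Big).\]
If $x\odot y=0$, then $(*)$ gives $x\otimes y=x\otimes ey=xe\otimes y=0$. So the
product is injective.

For surjectivity let $z\in D_A(X\oh Y)$. By Lemma \ref{plain}(1) we have
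$z=x_0\odot y_0+k$ with $k$ compact. Choose $W$ for $z$ and $k$. Then
\[z\equiv\Phi(z)\equiv\Phi(x_0\odot y_0)
=\big(W^*(1\otimes x_0)\big)\odot\big((1\otimes y_0)W\big).\]
Modulo compact matrices, both factors intertwine the representation $\pi$ on $H$
with $\pi\otimes1$ on $H\otimes H$. These two representations are unitarily
equivalent. After identifying them, the factors lie in $D_A(X)$ and $D_A(Y)$.

(3) Let $C$ be acyclic, and let $z\in D_A(C_n)$ lift a cycle of $P_A(C)$. Then
$dz$ is a cycle of the acyclic complex $(\Kc\otimes C)^\delta$, so $dz=dk$ with
$k$ compact. By Lemma \ref{plain}(3), $z-k=dy$ for some $y\in M(C_{n+1})$.
Represent $z$ and $k$ over a common operator space and choose $W$ for them.
Since $\Phi$ is natural, it commutes with $d$. Hence
\[d\Phi(y)=\Phi(z)-\Phi(k)\equiv z,\qquad\Phi(y)\in D_A(C_{n+1}).\]
So the given cycle is a boundary in $P_A(C)$.
\end{proof}

\end{document}
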